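\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{a4wide}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{conj}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\til}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{L^{(2)}}
\newcommand{\Vol}{\operatorname{Vol}}

\title[Figure-eights on Anosov manifolds]{The marked length spectrum of figure-eights on Anosov manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed Riemannian manifold of dimension at least $3$ with Anosov geodesic flow is determined, among all such manifolds, by the length of the shortest figure-eight in each homotopy class. The metrics need not be close, generic or non-positively curved. On a surface these data are equivalent to the marked length spectrum, so the result extends to every dimension the rigidity theorems of Otal, Croke and Guillarmou--Lefeuvre--Paternain. Within a $C^\infty$-compact family of Anosov metrics, the marked length spectrum and finitely many figure-eights determine a given metric, with H\"older stability. We also prove a global version of Croke's volume conjecture in which closed curves are replaced by graphs. We do not prove the Burns--Katok conjecture itself.
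\end{abstract}

\maketitle

\section{Introduction}

A smooth closed connected Riemannian manifold $(M,g)$ is called \emph{Anosov} if its geodesic flow is Anosov, as happens in negative curvature. Let $\Gamma=\pi_1(M)$ act on the universal cover $\til M$. The \emph{marked length spectrum} of $g$ is the function
\[
L_g:\Gamma\to[0,\infty),\qquad L_g(a):=\min_{x\in\til M}d_g(x,ax).
\]
For $a\neq1$, this is the length of the closed geodesic in the free homotopy class of $a$. The central question about $L_g$ is the following.

\begin{conj}[Burns--Katok \cite{BK}]\label{conj}
Two negatively curved metrics on a closed manifold with the same marked length spectrum are isometric.
\end{conj}

For surfaces this is a theorem of Otal \cite{Ot} and Croke \cite{Cr1}, which Guillarmou, Lefeuvre and Paternain \cite{GLP} extended to all oriented Anosov surfaces. In higher dimension, it holds within a conformal class (Katok \cite{Ka}) and when one of the metrics is locally symmetric (Hamenst\"adt \cite{Ha}, using \cite{BCG}). For a general metric $g_0$, Guillarmou and Lefeuvre \cite{GL} proved rigidity, stability and a volume inequality in a small $C^N$ neighbourhood of $g_0$; see also \cite{GKL}, and \cite{DDRO,Hu} for recent work on the unmarked spectrum.

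When $\dim M\geq3$, the results of \cite{GL} have two limitations. They are local, and they require the solenoidal injectivity of the X-ray transform on $2$-tensors. This injectivity is known for non-positively curved Anosov metrics \cite{CS} and for generic ones \cite{CL}, but not for all of them. Its analogue on simple manifolds was announced recently \cite{TT}.

This paper falls short of Conjecture \ref{conj}. It removes both limitations, but at the price of measuring one more kind of curve. A \emph{figure-eight} is a pair of loops with a common base point, and the base point may move during homotopies. The shortest length in a homotopy class of figure-eights is
\[
\LL_g(a,b):=\min_{x\in\til M}\big(d_g(x,ax)+d_g(x,bx)\big),\qquad a,b\in\Gamma .
\]
We call $\LL_g$ the \emph{marked figure-eight spectrum}. It contains $L_g$, since $\LL_g(a,1)=L_g(a)$. On an Anosov surface it contains nothing more, because
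\begin{equation}\label{eq:surface}
\LL_g(a,b)=\max\{L_g(a)+L_g(b),\,L_g(ab),\,L_g(ab^{-1})\}
\end{equation}
(Proposition \ref{prop:surface}). The two-dimensional rigidity theorems can therefore be read as statements about $\LL$. In this form they hold in every dimension.

\begin{theo}\label{th1}
Let $(M_0,g_0)$ and $(M,g)$ be Anosov manifolds with $\dim M_0\geq3$, whose fundamental groups are identified by an isomorphism. If $L_g=L_{g_0}$ and $\LL_g\geq\LL_{g_0}$, then the isomorphism is induced by an isometry $M\to M_0$.
\end{theo}

Together with \cite{GLP}, this gives:

\begin{coro}
Let $M$ be a closed oriented surface or a closed manifold of dimension at least $3$. Two Anosov metrics on $M$ have the same marked figure-eight spectrum if and only if they differ by a diffeomorphism homotopic to the identity.
\end{coro}

In particular, in any counterexample to Conjecture \ref{conj} or to its Anosov version, each of the two metrics must be strictly shorter than the other on some class of figure-eights.

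The proof is elementary. Long figure-eights detect whether two geodesics of $\til M$ meet. The geodesics through a point of $\til M$ thus correspond to a family of pairwise meeting geodesics of $\til M_0$. Invariance of domain shows that this family is concurrent, and this is where dimension $3$ is needed. Cross-ratios then show that the resulting map between points is an isometry.

The plan of proving concurrency first and isometry afterwards is that of Otal \cite{Ot}, who obtains concurrency on surfaces from the Gauss--Bonnet formula. The relation between lengths and cross-ratios is also due to him \cite{Ot2}. For manifolds with boundary of dimension at least $3$, Kurylev, Lassas and Uhlmann \cite{KLU} recovered a metric from the lengths of its broken geodesics, which also record intersections.

\medskip

Croke \cite[Question 6.8]{Cr2} asked whether $L_g\geq L_{g_0}$ implies $\Vol_g(M)\geq\Vol_{g_0}(M)$ in negative curvature. This is true for surfaces \cite{CD} and for nearby metrics \cite{GL}. We obtain a global answer if all graphs are measured. A \emph{net} is a continuous map $c$ from a finite graph to $M$. We write $L_g(c)$ for the infimum, over the homotopy class of $c$, of the sum of the lengths of the edges.

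\begin{theo}\label{th2}
Let $g_0$ be a non-positively curved metric on a closed connected manifold $M$, let $g$ be any Riemannian metric on $M$, and let $\kappa>0$. Then $L_{g_0}(c)\leq\kappa L_g(c)$ for all nets $c$ if and only if the identity is homotopic to a $\kappa$-Lipschitz map $(M,g)\to(M,g_0)$. If this holds with $\kappa=1$, then $\Vol_g(M)\geq\Vol_{g_0}(M)$, with equality only if $g$ is isometric to $g_0$.
\end{theo}

For two hyperbolic surfaces, closed curves already compute the best Lipschitz constant (Thurston \cite{Th}). In variable curvature they do not (Gogolev and Marshall Reber \cite{GR}). Theorem \ref{th2} follows from convex duality, by an argument that may be familiar to specialists of Lipschitz extension problems.

\medskip

Our last result says that, under a priori bounds, only finitely many numbers need to be added to the marked length spectrum. For a finite non-empty set $\mc P\subset\Gamma\times\Gamma$, put
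\[
\eps_{\mc P}(g):=\sup_{a\neq1}\Big|\frac{L_g(a)}{L_{g_0}(a)}-1\Big|+\max_{(a,b)\in\mc P}\big|\LL_g(a,b)-\LL_{g_0}(a,b)\big| .
\]

\begin{theo}\label{th3}
Let $(M,g_0)$ be an Anosov manifold of dimension $n\geq3$, let $\mc K$ be a $C^\infty$-compact set of Anosov metrics on $M$, and let $0<\beta<1$. There are a finite set $\mc P$ and a constant $C$ with the following property. For each $g\in\mc K$ there is a diffeomorphism $\phi$, homotopic to the identity, such that
\[
\|\phi^*g-g_0\|_{C^3}\leq C\,\eps_{\mc P}(g)^\beta .
\]
In particular, $g$ is isometric to $g_0$ if $L_g=L_{g_0}$ and $\LL_g=\LL_{g_0}$ on $\mc P$.
\end{theo}

No curvature or injectivity assumption is made here. The proof combines Theorem \ref{th1} and the estimates of \cite{GL} with a linear statement: figure-eights detect every possible element of the solenoidal kernel of the X-ray transform (Proposition \ref{prop:linear}).

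\section{The marked spectra and the boundary at infinity}

In this section $(M,g)$ is an Anosov manifold. We omit the index $g$ and fix a point $o\in\til M$. A \emph{line} is a complete geodesic of $\til M$.

\subsection{Busemann functions}
We use the following classical facts. See \cite{Kl,Eb1,Eb2,Es,Kn} for the first two and \cite{GH} for the last two.

\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item\label{F1} There are no conjugate points, so all lines are minimizing and two distinct lines meet at most once. The space $\til M$ is Gromov hyperbolic, with boundary $\partial\Gamma$. The map sending a unit vector to its foot and its forward endpoint is a homeomorphism $S\til M\to\til M\times\partial\Gamma$. The unit vector $v(x,p)$ at $x$ pointing to $p\in\til M\cup\partial\Gamma$ is continuous in $(x,p)$ for $p\neq x$. Distinct points $\xi,\eta\in\partial\Gamma$ are joined by a unique line $(\xi\eta)$. If $p_k\to\xi$ and $q_k\to\eta$, the geodesics from $p_k$ to $q_k$ converge to $(\xi\eta)$.

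\item\label{F2} The limit $B_\xi(x)=\lim_{p\to\xi}(d(x,p)-d(o,p))$ exists locally uniformly. It is $C^2$ in $x$, with gradient $-v(x,\xi)$ and with Hessian continuous in $(x,\xi)$. Along $(\xi\eta)$, the Hessian of $B_\xi+B_\eta$ is positive definite on the normal space of the line. This expresses the transversality of the stable and unstable bundles.

\item\label{F3} There is a constant $C$ such that, whenever $p,p'$ are nearest points to $x,x'$ on a line and $d(p,p')\geq C$,
\[
d(x,x')\geq d(x,p)+d(p,p')+d(p',x')-C .
\]
If lines $\sigma_k,\sigma_k'$ converge to lines with four distinct endpoints, then any sequence $x_k$ with $d(x_k,\sigma_k)+d(x_k,\sigma_k')$ bounded is itself bounded.

\item\label{F4} Each $a\neq1$ translates a line $(a^-a^+)$ by $L(a)$. For $\xi\neq\eta$, write $a_k\to(\xi,\eta)$ if $a_ko\to\xi$ and $a_k^{-1}o\to\eta$. This property does not depend on the metric, and it implies $L(a_k)\to\infty$, $a_k^+\to\xi$ and $a_k^-\to\eta$. Every pair $\xi\neq\eta$ is the limit of such a sequence.
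\end{enumerate}

For $\xi\neq\eta$, choose $z\in(\xi\eta)$ and define the \emph{excess}
\[
E_{\xi\eta}(x):=B_\xi(x)+B_\eta(x)-B_\xi(z)-B_\eta(z).
\]
It does not depend on $z$, and it depends continuously on $(\xi,\eta)$ in $C^2_{\rm loc}$.

\begin{lemm}\label{lem:excess}
The excess has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $p_k\to\xi$ and $q_k\to\eta$, with $p_k,q_k\in\til M$, then
\[
d(x,p_k)+d(x,q_k)-d(p_k,q_k)\to E_{\xi\eta}(x).
\]
\item $E_{\xi\eta}$ is non-negative and vanishes exactly on $(\xi\eta)$. Moreover $E_{\xi\eta}(x)\geq2d(x,(\xi\eta))-2C$.
\item For each $x$ there are $C_x,\delta_x>0$ such that
\[
E_{\xi\eta}(x)\leq C_x|v(x,\xi)+v(x,\eta)|^2\quad\text{whenever}\quad|v(x,\xi)+v(x,\eta)|<\delta_x .
\]
\end{enumerate}
\end{lemm}

\begin{proof}
(i) Choose $z_k\in[p_k,q_k]$ converging to $z$. Write $d(p_k,q_k)=d(z_k,p_k)+d(z_k,q_k)$ and use \ref{F2}.

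(ii) Non-negativity follows from (i). At a zero $x$ the gradient vanishes, so $v(x,\xi)=-v(x,\eta)$ and $x\in(\xi\eta)$. The lower bound follows from (i) and \ref{F3}, with $p_k,q_k$ taken on the line.

(iii) By \ref{F1}, the distance $r=d(x,(\xi\eta))$ is small when $|v(x,\xi)+v(x,\eta)|$ is small. Let $h:[0,r]\to\R$ be the restriction of $E_{\xi\eta}$ to a shortest segment from the line to $x$. This segment starts perpendicularly to the line, and $h(0)=h'(0)=0$. By \ref{F2} and compactness, there is $c>0$ such that $c\leq h''\leq1/c$ when $\delta_x$ is small enough. Hence
\[
|v(x,\xi)+v(x,\eta)|=|\nabla E_{\xi\eta}(x)|\geq cr,\qquad E_{\xi\eta}(x)\leq\frac{r^2}{2c}.\qedhere
\]
\end{proof}

\subsection{Long loops and long figure-eights}

\begin{lemm}\label{lem:loop}
If $a_k\to(\xi,\eta)$, the functions $D_k(x):=d(x,a_kx)-L(a_k)$ converge locally uniformly to $E_{\xi\eta}$. For large $k$ they satisfy $D_k(x)\geq2d(x,(a_k^-a_k^+))-C$.
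\end{lemm}

\begin{proof}
The lower bound is \ref{F3} applied to $x$ and $a_kx$. The $D_k$ are $2$-Lipschitz, so it suffices to prove pointwise convergence. Set
\[
e_k(m):=d(x,m)+d(x,a_k^{-1}m)-d(m,a_k^{-1}m).
\]
By Lemma \ref{lem:excess}, $e_k(m_k)\to E_{\xi\eta}(x)$ whenever $m_k\to\xi$ and $a_k^{-1}m_k\to\eta$. We use two such sequences.

First let $m_k$ lie on the axis of $a_k$, at distance $L(a_k)/2$ ahead of a point of the axis nearest to $o$. Then $d(m_k,a_k^{-1}m_k)=L(a_k)$, and the triangle inequality gives $D_k(x)\leq e_k(m_k)$.

Next let $m_k$ be the midpoint of $[x,a_kx]$. Then $d(x,m_k)+d(x,a_k^{-1}m_k)=d(x,a_kx)$ and $d(m_k,a_k^{-1}m_k)\geq L(a_k)$, so $D_k(x)\geq e_k(m_k)$.
\end{proof}

\begin{prop}\label{prop:limits}
Let $a_k\to(\xi,\eta)$ and $b_k\to(\xi',\eta')$, where the four points are distinct.
\begin{enumerate}[label=\textup{(\roman*)}]
\item One has
\[
\LL(a_k,b_k)-L(a_k)-L(b_k)\to\min_{\til M}\,(E_{\xi\eta}+E_{\xi'\eta'}).
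\]
Any sequence of points $x_k$ realizing $\LL(a_k,b_k)$ is bounded, and its limit points minimize $E_{\xi\eta}+E_{\xi'\eta'}$. The minimum is zero if and only if $(\xi\eta)$ meets $(\xi'\eta')$.
\item For every $x\in\til M$,
\[
L(a_kb_k)-L(a_k)-L(b_k)\to E_{\xi\eta}(x)+E_{\xi'\eta'}(x)-E_{\xi\eta'}(x)-E_{\xi'\eta}(x).
\]
\end{enumerate}
\end{prop}

\begin{proof}
(i) Using $o$ as a competitor shows that the left-hand side is bounded above. By Lemma \ref{lem:loop}, $x_k$ is then at bounded distance from both axes, so it is bounded by \ref{F3}. The remaining claims follow from locally uniform convergence and Lemma \ref{lem:excess}(ii).

(ii) By Lemma \ref{lem:excess}(i),
\[
d(x,a_kb_kx)=d(a_k^{-1}x,b_kx)=d(x,a_kx)+d(x,b_kx)-E_{\xi'\eta}(x)+o(1).
\]
In particular the Gromov product of $a_kx$ and $a_kb_kx$ at $x$ tends to infinity, so $a_kb_kx\to\xi$. In the same way $(a_kb_k)^{-1}x\to\eta'$. Thus $a_kb_k\to(\xi,\eta')$. It remains to apply Lemma \ref{lem:loop} to the displacements of $x$ by $a_kb_k$, $a_k$ and $b_k$.
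\end{proof}

\subsection{Figure-eights on surfaces}

\begin{prop}\label{prop:surface}
Formula \eqref{eq:surface} holds on every Anosov surface.
\end{prop}

\begin{proof}
The triangle inequality shows that $\LL(a,b)$ is at least each of the three terms. For the converse we may assume $a,b\neq1$. At a point $x$ realizing $\LL(a,b)$, the first variation formula gives
\[
v(x,ax)+v(x,a^{-1}x)+v(x,bx)+v(x,b^{-1}x)=0 .
\]
In a plane, two unit vectors with non-zero sum are determined by that sum up to order. So the four vectors split into two opposite pairs.

If $v(x,a^{-1}x)$ is paired with $v(x,ax)$, then $x$ lies on the axes of $a$ and $b$, and $\LL(a,b)=L(a)+L(b)$. If it is paired with $v(x,b^{\pm1}x)$, the two loops join into a smooth closed geodesic in the class of $ab^{\pm1}$, and $\LL(a,b)=L(ab^{\pm1})$.
\end{proof}

\section{Families of pairwise meeting geodesics}

Lines of Euclidean space that meet pairwise are either concurrent or coplanar. We prove a substitute for this fact on Anosov manifolds, and then use the Euclidean fact itself in the linearized problem.

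\subsection{Pencils}
Let $(M,g)$ and $(M_0,g_0)$ be Anosov manifolds with the same fundamental group $\Gamma$. They have the same dimension $n$, since $\partial\Gamma$ is an $(n-1)$-sphere. We say that a line of $\til M$ and a line of $\til M_0$ \emph{correspond} if they have the same endpoints. In this subsection lines are unoriented, and they are topologized by their pairs of endpoints.

\begin{prop}\label{prop:pencil}
Assume that $n\geq3$, and that lines which meet in $\til M$ correspond to lines which meet in $\til M_0$. Then for each $y\in\til M$ there is a unique $x\in\til M_0$ such that the lines through $y$ correspond exactly to the lines through $x$.
\end{prop}

\begin{proof}
The lines through $y$ are parametrized by the projective space $P=\mathbb P(T_y\til M)$. For $\ell\in P$, let $\sigma(\ell)$ be the corresponding line of $\til M_0$. The map $\sigma$ is continuous, and by \ref{F1},
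\begin{equation}\label{eq:partition}
\text{each point of }\partial\Gamma\text{ is an endpoint of }\sigma(\ell)\text{ for exactly one }\ell\in P .
\end{equation}
Choose $\ell_1\neq\ell_2$. The lines $\sigma_i=\sigma(\ell_i)$ meet at a single point $x$. Parametrize them by arclength, with $\sigma_i(0)=x$.

Suppose that some $\sigma(\ell_0)$ misses $x$. Since $n\geq3$, there is a projective plane $Q\subset P$ containing $\ell_0$. The set
\[
O:=\{\ell\in Q:\ x\notin\sigma(\ell)\}
\]
is open in $Q$ and non-empty. Let $T=(\R\setminus\{0\})^2$. For $t=(t_1,t_2)\in T$, let $\Sigma(t)$ be the line through the two distinct points $\sigma_1(t_1)$ and $\sigma_2(t_2)$. It depends continuously on $t$. It misses $x$, since otherwise it would equal both $\sigma_1$ and $\sigma_2$.

For $\ell\in O$, the line $\sigma(\ell)$ meets each $\sigma_i$ exactly once, away from $x$. Hence $\sigma(\ell)=\Sigma(\tau(\ell))$ for a unique $\tau(\ell)\in T$, and $\tau:O\to T$ is injective.

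The map $\tau$ is also continuous. Indeed, let $\ell^k\to\ell$ in $O$. By \eqref{eq:partition} and \ref{F3}, the intersection points of $\sigma(\ell^k)$ with $\sigma_i$ stay bounded. Their only possible limit is the intersection point of $\sigma(\ell)$ with $\sigma_i$.

By invariance of domain, $\tau(O)$ is open in $T$. It is also closed in $T$, because $\tau(O)=\Sigma^{-1}(\sigma(Q))$ and $\sigma(Q)$ is compact. So $\tau(O)$ contains one of the four open quadrants. Let $|t_1|$ and $|t_2|$ tend to infinity in that quadrant. By \ref{F1}, $\Sigma(t)$ converges to a line joining an endpoint of $\sigma_1$ to an endpoint of $\sigma_2$. This limit belongs to the compact set $\sigma(Q)$, which contradicts \eqref{eq:partition}.

Thus every $\sigma(\ell)$ passes through $x$. By \eqref{eq:partition}, every line through $x$ arises in this way. The point $x$ is unique because distinct lines meet at most once.
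\end{proof}

\subsection{The linearized problem}
Fix an Anosov manifold $(M,g_0)$ with geodesic vector field $X$. We use the notation of \cite{GL}. A symmetric $m$-tensor $f$ defines the function $\pi_m^*f(v)=f(v,\dots,v)$ on $SM$. The symmetrized covariant derivative is $D$, and $f$ is \emph{solenoidal} if $D^*f=0$. The X-ray transform $I_2f\in\ell^\infty$ is the family of averages of $\pi_2^*f$ over the closed geodesics. The space
\[
\mc N:=\ker I_2\cap\ker D^*
\]
is finite-dimensional and consists of smooth tensors; see \cite{DS} and \cite[Remark 4.1]{GL}.

By a \emph{minimal figure-eight} $\omega$ in the class $(a,b)$, with $a,b\neq1$, we mean the pair of segments $[x,ax]$ and $[x,bx]$, where $x$ realizes $\LL_{g_0}(a,b)$. We write $\int_\omega f$ for the sum of the integrals of $\pi_2^*f$ along these two segments. Using $\omega$ as a competitor and the inequality $\sqrt{1+s}\leq1+s/2$, we get for every metric $g_0+f$
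\begin{equation}\label{eq:concave}
\LL_{g_0+f}(a,b)\leq\LL_{g_0}(a,b)+\frac12\int_\omega f .
\end{equation}

\begin{prop}\label{prop:linear}
If $n\geq3$, there are minimal figure-eights $\omega_1,\dots,\omega_J$ and a constant $c>0$ such that
\[
\min_j\int_{\omega_j}h\leq-c\,\|h\|_{C^3}\qquad\text{for all }h\in\mc N .
\]
\end{prop}

\begin{proof}
The unit sphere of $\mc N$ is compact. It is therefore enough to show that $h=0$ whenever $h\in\mc N$ satisfies $\int_\omega h\geq0$ for all minimal figure-eights $\omega$.

By the smooth Liv\v sic theorem \cite{LMM}, $\pi_2^*h=Xu$ for some $u\in C^\infty(SM)$. Since $\pi_2^*h$ is even in $v$ and $X$ reverses parity, we may take $u$ odd. Lift $u$ to $S\til M$. For a minimal figure-eight based at $x$, the assumption reads
\begin{equation}\label{eq:four}
u(v(x,ax))+u(v(x,a^{-1}x))+u(v(x,bx))+u(v(x,b^{-1}x))=-\int_\omega h\leq0 .
\end{equation}

Fix any $x\in\til M$, two independent unit vectors $w,w'$ at $x$, and a unit vector $e$ orthogonal to both. Set
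\begin{align*}
v_1(t)&=w\cos t+e\sin t, & v_2(t)&=-w\cos t+e\sin t,\\
v_3(t)&=w'\cos t-e\sin t, & v_4(t)&=-w'\cos t-e\sin t .
\end{align*}
For small $|t|$, the endpoints $\xi_i=\xi_i(t)$ of these vectors are distinct. The four vectors sum to zero, so $x$ is a critical point of $\Psi_t:=E_{\xi_1\xi_2}+E_{\xi_3\xi_4}$.

We claim that $x$ is the only minimizer of $\Psi_t$ when $|t|$ is small. The function $\Psi_0$ vanishes only at $x$. Its Hessian there is the sum of two non-negative forms with kernels $\R w$ and $\R w'$, so it is positive definite. By Lemma \ref{lem:excess}(ii) and \ref{F3}, the minimizers of $\Psi_t$ stay bounded as $t\to0$, hence they converge to $x$. On a fixed small ball about $x$, the Hessian of $\Psi_t$ is positive definite for small $|t|$. In that ball $\Psi_t$ increases strictly along each geodesic issuing from $x$, which proves the claim.

For such a $t$, take $a_k\to(\xi_1,\xi_2)$ and $b_k\to(\xi_3,\xi_4)$. By Proposition \ref{prop:limits}(i), the base points of minimal figure-eights in the classes $(a_k,b_k)$ converge to $x$. Passing to the limit in \eqref{eq:four} gives
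\[
\sum_{i=1}^4u(v_i(t))\leq0 .
\]
Equality holds at $t=0$ because $u$ is odd, so the derivative at $t=0$ vanishes.

Let $U$ be the extension of $u|_{S_x\til M}$ to $T_x\til M\setminus\{0\}$ that is positively homogeneous of degree $1$. Its gradient is even, and the vanishing of the derivative says that
\[
\langle\nabla U(w)-\nabla U(w'),e\rangle=0 .
\]
Thus $\nabla U(w)-\nabla U(w')\in\operatorname{span}(w,w')$. In other words, the affine lines $\lambda_w:=\nabla U(w)+\R w$ of $T_x\til M$ meet pairwise.

Let $p$ be the intersection point of $\lambda_w$ and $\lambda_{w'}$. If $v\notin\operatorname{span}(w,w')$, then $\lambda_v$ meets the plane containing these two lines only once, so it passes through $p$. Such vectors $v$ are dense in the sphere, since $n\geq3$. Therefore $\nabla U(v)-p\in\R v$ for all $v$, and $U-\langle p,\cdot\rangle$ is constant on the unit sphere. Being odd, it vanishes.

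We have shown that $u$ is linear on every fibre. So $u=\pi_1^*\vartheta$ for a smooth $1$-form $\vartheta$, and $h=D\vartheta$. Finally $\|h\|_{L^2}^2=\langle\vartheta,D^*h\rangle_{L^2}=0$.
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{th1}}
Objects attached to $g_0$ carry the index $0$.

Suppose that two distinct lines $(\xi\eta)$ and $(\xi'\eta')$ of $\til M$ meet. Their four endpoints are distinct by \ref{F1}. Take $a_k\to(\xi,\eta)$ and $b_k\to(\xi',\eta')$. The hypotheses and Proposition \ref{prop:limits}(i) give
\[
0\leq\LL_{g_0}(a_k,b_k)-L_{g_0}(a_k)-L_{g_0}(b_k)\leq\LL_g(a_k,b_k)-L_g(a_k)-L_g(b_k)\to0 .
\]
By the same proposition, the corresponding lines of $\til M_0$ meet. Proposition \ref{prop:pencil} therefore defines a map $F:\til M\to\til M_0$, $y\mapsto x$. It is $\Gamma$-equivariant by uniqueness.

Fix $y$ and let $x=F(y)$. For $\xi\in\partial\Gamma$, let $\bar\xi$ be the other endpoint of the line through $y$ and $\xi$. It is also the other endpoint of the line through $x$ and $\xi$. For $\xi\neq\eta$, set
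\[
\Delta(\xi,\eta):=E_{\xi\eta}(y)-E^0_{\xi\eta}(x).
\]
Then $\Delta(\xi,\bar\xi)=0$. Since $L_g=L_{g_0}$, Proposition \ref{prop:limits}(ii) gives
\[
\Delta(\xi,\eta)+\Delta(\xi',\eta')=\Delta(\xi,\eta')+\Delta(\xi',\eta)
\]
for any four distinct points. By continuity, this holds whenever $\{\xi,\xi'\}\cap\{\eta,\eta'\}=\emptyset$.

Fix $\eta$. Let $\xi,\xi'\neq\eta$ be the endpoints of two close unit vectors $v,v'$ at $x$. Taking $\eta'=\bar\xi$ and using Lemma \ref{lem:excess}(ii) and (iii), we obtain
\[
\Delta(\xi',\eta)-\Delta(\xi,\eta)=\Delta(\xi',\bar\xi)\geq-E^0_{\xi'\bar\xi}(x)\geq-C_x|v'-v|^2 .
\]
Exchanging $\xi$ and $\xi'$ yields
\[
|\Delta(\xi',\eta)-\Delta(\xi,\eta)|\leq C_x|v'-v|^2 .
\]
So $\Delta(\cdot,\eta)$, viewed as a function on the unit sphere at $x$ with one point removed, has zero differential. It is constant, and it vanishes at $\bar\eta$. Hence $\Delta=0$.

We now know that $E_{\xi\eta}=E^0_{\xi\eta}\circ F$ for all $\xi\neq\eta$. Subtract the values at two points $y,y'$ and let $\eta\to\xi$. This gives
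\[
B_\xi(y)-B_\xi(y')=B^0_\xi(F(y))-B^0_\xi(F(y')).
\]
In either space, the maximum of such a difference over $\xi$ is the distance between the two points. So $F$ preserves distances. Its image is open by invariance of domain and closed by completeness, hence $F$ is onto. By the Myers--Steenrod theorem $F$ is a Riemannian isometry, and it descends to the required isometry $M\to M_0$.\qed

\subsection{Volume comparison. Proof of Theorem \ref{th2}}
A $\kappa$-Lipschitz map homotopic to the identity clearly gives $L_{g_0}(c)\leq\kappa L_g(c)$ for all nets. Conversely, assume these inequalities. Write $d$ and $d_0$ for the two distances on $\til M$.

Let $S\subset\til M$ be a countable dense $\Gamma$-invariant set, and let $(p_j,q_j)_{j\geq1}$ represent the $\Gamma$-orbits in $S\times S$. For $m\geq1$, let $\mc C_m$ be the set of $\lambda\in\R^m$ for which some equivariant map $\varphi:S\to\til M$ satisfies
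\[
d_0(\varphi(p_j),\varphi(q_j))\leq\lambda_j,\qquad j=1,\dots,m .
\]
This set is non-empty. It is convex, because two equivariant maps can be joined along $g_0$-geodesics and $d_0$ is a convex function on $\til M\times\til M$.

We claim that $\lambda^*:=(\kappa\,d(p_j,q_j))_{j\leq m}$ lies in the closure of $\mc C_m$. Otherwise there are $w\in\R^m$ and $A\in\R$ such that
\[
\sum_jw_j\lambda_j\geq A>\sum_jw_j\lambda_j^*\qquad\text{for all }\lambda\in\mc C_m .
\]
Increasing a coordinate preserves $\mc C_m$, so $w_j\geq0$. Since $\mc C_m\subset[0,\infty)^m$, both inequalities survive a small increase of the $w_j$. After rescaling, we may thus assume that the $w_j$ are positive integers.

Let $c$ be the net whose vertices are the projections to $M$ of the points $p_j,q_j$ with $j\leq m$, and which has $w_j$ edges along the projection of a shortest $g$-path from $p_j$ to $q_j$. Then $\kappa L_g(c)\leq\sum_jw_j\lambda^*_j<A$.

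On the other hand, lifting a homotopy of $c$ moves the lifted vertices equivariantly. Leaving the other points of $S$ fixed, we obtain an equivariant map $\varphi$ such that each deformed edge of type $j$ lifts to a path from $\varphi(p_j)$ to $\varphi(q_j)$. Hence $L_{g_0}(c)\geq A$. This contradiction proves the claim.

By the claim, there are equivariant maps $\varphi_m:S\to\til M$ with
\[
\limsup_{m\to\infty}d_0(\varphi_m(p),\varphi_m(q))\leq\kappa\,d(p,q)\qquad\text{for all }p,q\in S .
\]
Choose $a_m\in\Gamma$ such that $a_m\varphi_m(p_1)$ stays in a compact set. For each $s$ in a finite generating set of $\Gamma$, the element $a_msa_m^{-1}$ moves this point by a bounded amount, so it takes finitely many values. Along a subsequence, conjugation by $a_m$ is therefore a fixed inner automorphism $\rho$.

A diagonal argument gives a pointwise limit of the maps $a_m\varphi_m$. This limit is $\rho$-equivariant and $\kappa$-Lipschitz. It extends to $\til M$ and descends to a $\kappa$-Lipschitz map $\psi:(M,g)\to(M,g_0)$. Since $M$ is aspherical and $\rho$ is inner, $\psi$ is homotopic to the identity.

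In particular $\psi$ is onto, so $\Vol_g(M)\geq\Vol_{g_0}(M)$ when $\kappa=1$. A $1$-Lipschitz map of degree one between closed oriented manifolds of equal volume is an isometry \cite[Appendix C]{BCG}. Applying this to $\psi$, or to its lift to the orientation cover, settles the case of equality.\qed

\subsection{Stability and finite data. Proof of Theorem \ref{th3}}
We need three statements from \cite{GL}, valid for any Anosov metric $g_0$. Fix an integer $N\geq4$.

\begin{enumerate}[label=(\alph*)]
\item \cite[Lemma 4.1]{GL}. For each $\delta>0$, if $g$ is close enough to $g_0$ in $C^{N+1}$, there is a $C^N$ diffeomorphism $\phi$, homotopic to the identity, such that $f=\phi^*g-g_0$ is solenoidal and $\|f\|_{C^N}<\delta$.
\item \cite[Proposition 2.1]{GL}. If $\|f\|_{C^3}$ is small, then
\[
\|I_2f\|_{\ell^\infty}\leq2\sup_{a\neq1}\Big|\frac{L_{g_0+f}(a)}{L_{g_0}(a)}-1\Big|+C\|f\|_{C^3}^2 .
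\]
\item \cite[Theorem 5 and Remark 4.1]{GL}, with $\nu=1/2$. If $f'$ is a solenoidal $C^3$ tensor that is $L^2$-orthogonal to $\mc N$, then
\[
\|f'\|_{H^{-2}}\leq C\,\|I_2f'\|_{\ell^\infty}^{1/4}\,\|f'\|_{C^3}^{3/4}.
\]
\end{enumerate}

\emph{Metrics near $g_0$.} Choose $N$ so large that $\theta:=(n/2+6)/(N+2)$ satisfies
\[
\theta\leq\frac1{10},\qquad\frac{1-\theta}{1+3\theta}\geq\beta .
\]
Let $\mc P_1$ be the set of classes of the figure-eights $\omega_j$ of Proposition \ref{prop:linear}. Let $g$ be close to $g_0$ in $C^{N+1}$, and let $f$ be given by (a), with $\delta\leq1$. The metrics $g$ and $g_0+f$ have the same spectra $L$ and $\LL$. Put $\eps=\eps_{\mc P_1}(g)$ and $A=\|f\|_{C^3}$. We may assume $\eps\leq1$.

Write $f=h+f'$, with $h\in\mc N$ and $f'\perp\mc N$. Since $\mc N$ is a finite-dimensional space of smooth tensors, $\|f'\|_{C^3}\leq CA$ and $\|f'\|_{H^N}\leq C$. As $I_2f'=I_2f$, statements (b) and (c) give
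\[
\|f'\|_{H^{-2}}\leq C\big(\eps^{1/4}A^{3/4}+A^{5/4}\big).
\]
By the embedding $H^{n/2+4}\subset C^3$ and interpolation between $H^{-2}$ and $H^N$,
\[
\|f'\|_{C^3}\leq C\big(\eps^{1/4}A^{3/4}\big)^{1-\theta}+CA^{9/8}.
\]

The figure-eights control the component $h$. By \eqref{eq:concave}, $\int_{\omega_j}f\geq-2\eps$ for all $j$. Proposition \ref{prop:linear} then gives
\[
c\,\|h\|_{C^3}\leq\max_j\Big(-\int_{\omega_j}h\Big)\leq2\eps+C\|f'\|_{C^0}.
\]
Adding the estimates for $h$ and $f'$, we find
\[
A\leq C\eps+C\big(\eps^{1/4}A^{3/4}\big)^{1-\theta}+CA^{9/8}.
\]
For $\delta$ small enough, the last term is absorbed by the left-hand side. Hence
\[
A\leq C\eps^{(1-\theta)/(1+3\theta)}\leq C\eps^\beta .
\]
This proves the desired estimate on an open $C^{N+1}$ neighbourhood $\mc V$ of $g_0$.

\medskip

\emph{The remaining metrics.} Let $\mc U$ be the set of smooth metrics $g$ such that $\psi^*g\in\mc V$ for some smooth diffeomorphism $\psi$ homotopic to the identity. This set is open in the $C^\infty$ topology. The estimate holds on it, because $L$ and $\LL$ are invariant under such diffeomorphisms.

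By Theorem \ref{th1}, each $g\in\mc K\setminus\mc U$ satisfies $\LL_g(a,b)\neq\LL_{g_0}(a,b)$ for some pair $(a,b)$. The set $\mc K\setminus\mc U$ is compact, and $g\mapsto\LL_g(a,b)$ is continuous. So there is a finite set $\mc P_2$ such that $\eps_{\mc P_2}$ is bounded below by a positive constant on $\mc K\setminus\mc U$. There the estimate holds with $\phi=\mathrm{id}$ and $C$ large enough. The theorem follows with $\mc P=\mc P_1\cup\mc P_2$.\qed

\end{document}
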